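\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{stheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\he}{\mathbb H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hol}{\operatorname{hol}}

\begin{document}

\title[Bi-Lipschitz Darboux charts at the critical exponent]{Bi-Lipschitz Darboux charts at the critical exponent, and parametrizations of metric spaces by Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noncollapsed pseudohermitian manifold whose curvature and torsion are small in scale invariant Lebesgue norms is shown to have almost isometric Darboux charts of definite size. This is a nonlinear counterpart of the existence of bounded primitives for Rumin forms at the critical exponent. It is deduced from a criterion for a metric space to be bi-Lipschitz to a Heisenberg group.
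\end{abstract}

\keywords{Heisenberg groups, bounded primitives, Darboux theorem, pseudohermitian manifolds, bi-Lipschitz parametrization}
\subjclass{53C17, 53D10, 32V05, 30L10, 58A10}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}

Bourgain and Brezis \cite{BB1,BB2} showed that exact $L^n$ forms of degree at least $2$ in dimension $n$ have bounded primitives, although functions with gradient in $L^n$ can be unbounded. Baldi, Franchi and Pansu \cite{BFP} obtain continuous primitives on the Heisenberg group $\he$, for Rumin's differential $d_c$. The critical exponent is then $Q=2n+2$, or $Q/2$ in the degree where $d_c$ has order two.

In degree $2$, their theorem says that a coframe whose differential is small in the critical norm is uniformly close to the differential of a map. Behind it lies a nonlinear question: \emph{does control of curvature at the critical exponent produce bi-Lipschitz charts on a contact manifold?} The linear theorem does not answer it. The space is no longer known to be $\he$, and the map has to be a contact map.

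For surfaces, the corresponding question is answered by the theorems of Toro \cite{To1}, M\"uller and \v{S}ver\'ak \cite{MS}, Fu \cite{Fu}, and Bonk and Lang \cite{BL}. In contact geometry, Etnyre, Komendarczyk and Massot \cite{EKM}, and Agrachev, Baranzini, Bellini and Rizzi \cite{ABBR}, estimate the size of standard or tight neighbourhoods under pointwise curvature bounds. Austin \cite{Au} proves bi-Lipschitz equivalence for a class of conformal deformations of $\mathbb H^1$. We know of no earlier result for general contact manifolds at the critical exponent.

We answer the question positively. Manifolds are smooth, connected, of dimension $2n+1$, and carry their Carnot--Carath\'eodory distance. A ball $B(x,r)$ is \emph{$v$-noncollapsed} if it is relatively compact and $\vol B(y,s)\ge vs^Q$ whenever $d(x,y)+s\le r$. On a strictly pseudoconvex pseudohermitian manifold, with Webster curvature tensor $R$ and torsion $\tau$, consider the scale invariant quantity
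$$
E(U)=\|R\|_{L^{Q/2}(U)}+\|\tau\|_{L^{Q/2}(U)}\qquad(n\ge2).
$$
When $n=1$, we add to it $\|\nabla_bR\|_{L^{4/3}(U)}+\|\nabla_b\tau\|_{L^{4/3}(U)}$, where $\nabla_b$ is the horizontal covariant derivative.

\begin{stheorem}\label{T1}
There is $C=C(n)$, and for every $v>0$ there are $\eps_0,c>0$, such that the following holds for $0<\eps\le\eps_0$ on every pseudohermitian manifold $M$.
\begin{itemize}
\item[i)] If $B(x,r)$ is $v$-noncollapsed and $E(B(x,r))\le\eps$, there is a smooth contact embedding $\Phi:B(x,cr)\to\he$ which changes the lengths of horizontal vectors by a factor at most $1+C\eps$. Its image contains the ball of radius $cr/2$ about $\Phi(x)$.
\item[ii)] If all balls are $v$-noncollapsed and $E(M)\le\eps$, then $M$ is $(1+C\eps)$-bi-Lipschitz homeomorphic to $\he$, and its contact structure is tight.
\end{itemize}
\end{stheorem}

Even for a conformal change $e^{2u}\theta$ of the flat structure, the identity map is not such a chart, since $E$ can be small while the oscillation of $u$ is large.

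The next statement is the direct nonlinear analogue of the theorem of \cite{BFP} in degree $2$. Let $\eta^0$ be a contact form with kernel $\xi$. Let $\eta=(\eta^1,\dots,\eta^{2n})$ be $1$-forms which vanish on the Reeb field and satisfy $d\eta^0=-\sum_i\eta^i\wedge\eta^{n+i}$. Declare $\eta$ orthonormal on $\xi$.

\begin{stheorem}\label{T2}
Theorem \ref{T1} remains true with
$$
E=\|d_c\eta\|_{L^Q}\quad(n\ge2),\qquad
E=\|d_c\eta\|_{L^{2}}+\|d\eta|_\xi\|_{L^4}\quad(n=1).
$$
Moreover, the horizontal part $z\in\R^{2n}$ of $\Phi=(z,t)$ satisfies
$$
\|(\eta-dz)|_\xi\|_{L^\infty}\le C\eps .
$$
\end{stheorem}

Thus $d_c\eta$ has a bounded primitive $\eta-dz$ for which $z$ is part of a system of Darboux coordinates.

Both theorems come from a construction which works in metric spaces. Equip $\he$ with the Kor\'anyi distance. Call a ball $B(x,r)$ of a metric space \emph{$\beta$-flat} if there is a map $\varphi:B(x,r)\to\he$, with $\varphi(x)=0$, which changes distances by at most $\beta r$ and whose image comes within $\beta r$ of every point of the ball of radius $r$ about $0$. A \emph{Dini function} is a nondecreasing $\omega:[0,1]\to[0,\infty)$ with
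$$
\|\omega\|:=\sum_{k\ge0}\omega(2^{-k})<\infty .
$$

\begin{stheorem}\label{T3}
There are $\eps_0,C>0$, depending only on $n$, with the following property. Let $X$ be a complete metric space, $\mu$ a Borel measure on $X$ of mass at most $1$, and $\omega$ a Dini function with $\|\omega\|\le\eps\le\eps_0$. If every ball $B$ is $\omega(\mu(B))$-flat, then $X$ is $(1+C\eps)$-bi-Lipschitz homeomorphic to $\he$.

If this is assumed only for radii at most $1$, then every ball of radius $1/100$ has a $(1+C\eps)$-bi-Lipschitz embedding in $\he$ whose image contains a ball of radius $1/300$.
\end{stheorem}

For Euclidean models, Cheeger and Colding \cite[Appendix 1]{CC} obtain bi-H\"older charts from uniform flatness. They obtain bi-Lipschitz charts when the supremum of the flatness numbers at scale $2^{-k}$ is summable in $k$; see also \cite{GV}, and \cite{To2,DT} for subsets of Euclidean space. In Theorem \ref{T3}, the flatness numbers of the balls around a given point need not be summable, nor even tend to zero. It is also enough that the flatness numbers of all dyadic balls be small in $\ell^p$ for \emph{some} finite $p$ (Remark \ref{lp}).

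The exponents in Theorem \ref{T1} are the lowest allowed by scaling; see Remark \ref{sharp}. We do not know whether the terms in $\nabla_bR$ and $\nabla_b\tau$ can be dropped in dimension three.

\subsection{The method}

As in Reifenberg's and Cheeger--Colding's constructions, we pass from one scale to the next. At each scale, the map under construction is described by one affine map of $\he$ for each point of a net. Two ideas are used in the refinement.

First, affine contact vector fields correspond to polynomial Hamiltonians of degree $2$, and Hamiltonians can be glued by partitions of unity. (They also drive the quasiconformal flows of Kor\'anyi and Reimann \cite{KR}.) We glue them and take Taylor polynomials on the finer net. This contracts the mismatch between neighbouring affine maps.

Second, the linear parts drift from scale to scale, and the total drift may be infinite. This is the logarithm that separates the critical Sobolev space from $L^\infty$. Our scheme has no drift near the points of the net, and we put these points where $\mu$ concentrates. Drift at a point then occurs only at scales where the mass of the balls around it is halved, so it is summable. This choice is reminiscent of heavy paths in trees and of majorizing measures.

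On a manifold, the affine transition maps come from parallel transport along a random network of horizontal paths, as in the Federer--Fleming deformation theorem. This improves a given chart. A continuity argument, modelled on the harmonic radius argument of \cite{An}, then yields charts of definite size. The linear theorem of \cite{BFP} is not used.

\subsection{Organization of the paper}

Section \ref{S2} fixes notation. The construction is carried out in Section \ref{S3}, and Theorem \ref{T3} is proved in Section \ref{S4}. Section \ref{S5} states a theorem that contains Theorems \ref{T1} and \ref{T2}, and shows how to improve a chart. Section \ref{S6} completes its proof.

\section{Heisenberg groups}\label{S2}

\subsection{Definitions}

Let $\sigma$ be the standard symplectic form of $\R^{2n}=\mathbb C^n$. The group $\he$ is $\R^{2n}\times\R$ with the law
$$
(z,t)(z',t')=(z+z',t+t'+\tfrac12\sigma(z,z')).
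$$
Its contact form is $\theta=dt-\frac12\sigma(z,dz)$, its dilations are $\delta_r(z,t)=(rz,r^2t)$, and $W_1,\dots,W_{2n}$ is its left invariant horizontal frame.

The symbol $d_H$ denotes the Kor\'anyi distance, defined by the gauge $(|z|^4+16t^2)^{1/4}$, in Section \ref{S4}. It denotes the Carnot--Carath\'eodory distance in Sections \ref{S5} and \ref{S6}, and either one elsewhere. We write $B_s$ for the $d_H$-ball of radius $s$ about $0$, and $|\cdot|$ for Euclidean norms. On bounded sets,
$$
C^{-1}|p-q|\le d_H(p,q)\le C|p-q|^{1/2}.
$$

\subsection{Affine maps and their Hamiltonians}

Let $\A$ be the group of maps
$$
g(z,t)=q\cdot(Lz,ct),\qquad q\in\he,\quad L^*\sigma=c\sigma,\quad c\ne0 .
$$
They are affine maps of $\R^{2n+1}$. We write $L=L(g)$ and $c=c(g)$.

Let $K_0$ be the group of orthogonal maps with $L^*\sigma=\pm\sigma$. For a closed subgroup $K\subset K_0$, a \emph{$K$-motion} is an element of $\A$ with $L(g)\in K$. A \emph{motion} is a $K_0$-motion. Motions preserve both distances. Conversely, an isometry between connected open subsets of $\he$ is the restriction of a motion \cite{LO}. This applies to the Kor\'anyi distance too, since its length metric is the Carnot--Carath\'eodory distance.

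The map $V\mapsto\theta(V)$ identifies the Lie algebra of $\A$ with the space $\mathcal P$ of polynomials of homogeneous degree at most $2$. So $\exp h\in\A$ is defined for $h\in\mathcal P$, and
$$
g\exp(h)g^{-1}=\exp(g_*h),\qquad g_*h:=c(g)\,h\circ g^{-1}.
$$

For a smooth function $H$, let $J_pH\in\mathcal P$ be its Taylor polynomial at $p$. It is characterized by $(H-J_pH)(p')=O(d_H(p,p')^3)$. Hence $J_ph=h$ for $h\in\mathcal P$, and $J_{gp}(g_*H)=g_*J_pH$.

Let $p\in B_{3/2}$ and $d_H(p,q)\le20\lambda$, with $\lambda$ small. Let $g\in\A$ satisfy $g(0)=p$ and $L(g)\in\lambda K_0$. Then
\begin{equation}\label{taylor}
|(g^{-1})_*(J_qH-J_pH)|\le C(n)\,\lambda\,\|H\|_{C^3(B_2)} .
\end{equation}
Indeed, both polynomials are within $C\lambda^3\|H\|_{C^3}$ of $H$ on $g(B_1)$, and $|c(g)|=\lambda^2$.

\section{Atlases and a parametrization theorem}\label{S3}

Fix a closed subgroup $K\subset K_0$. Two constants $0<\lambda\le1/100$ and $0<\kappa\le\lambda/100$, depending only on $n$, are chosen below. Put $r_j=\lambda^j$.

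\begin{definition}\label{atlas}
Let $X$ be a metric space in which the closed ball of radius $1$ about $x_0$ is complete, and let $D\ge2$. An \emph{$(\eps,D)$-atlas} around $x_0$ consists of a Borel measure $\mu$ of mass at most $1$, a Dini function $\omega$ with $\|\omega\|\le\eps$, and maps
$$
\varphi_{x,j}:B(x,100r_j)\to\he,\qquad x\in B(x_0,30),\quad j\ge0,
$$
with the following properties.
\begin{itemize}
\item[(A1)] $\varphi_{x,j}(x)=0$, every point of $B_{99}$ is within $\kappa$ of the image of $\varphi_{x,j}$, and
$$
|d_H(\varphi_{x,j}(y),\varphi_{x,j}(y'))-d(y,y')/r_j|\le\kappa .
$$
\item[(A2)] If $i\in\{j,j+1\}$ and $d(x,y)\le30r_j$, there is $g\in\A$ with $L(g)\in(r_i/r_j)K$ and
$$
|\varphi_{x,j}-g\circ\varphi_{y,i}|\le\omega\bigl(\mu(B(x,Dr_j))\bigr)\quad\text{on }B(y,30r_i).
$$
\end{itemize}
\end{definition}

\begin{proposition}\label{param}
There are $\eps_0,C>0$, depending on $n$ and $D$, such that an $(\eps,D)$-atlas with $\eps\le\eps_0$ yields a $2$-bi-Lipschitz map $\Phi:B(x_0,1)\to\he$ with the following properties. We have $\Phi(x_0)=0$, and the image contains $B_{1/3}$. For all $x\in B(x_0,1)$ and $j\ge0$, there is $g\in\A$ with $L(g)\in r_jK$ and
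\begin{equation}\label{close}
|g^{-1}\circ\Phi-\varphi_{x,j}|\le C\eps\quad\text{on }B(x,2r_j)\cap B(x_0,1).
\end{equation}
\end{proposition}

The proof occupies this section. Constants in $O(\cdot)$ may depend on $n,\lambda,D$. We take $\eps_0$ so small that Euclidean errors $O(\eps)$ change the distances $d_H$ by less than $\kappa/10$.

\subsection{The choice of nets}

Call $x$ \emph{heavy at level $j$} if
$$
\mu(B(x,r_j/40))>\tfrac12\mu(B(x,2r_j)).
$$
Two heavy points at distance less than $r_j$ are at distance less than $r_j/20$. Otherwise their small balls would be disjoint and contained in both large balls. The point whose small ball has the lesser mass would then not be heavy.

Let $U_j=B(x_0,1+20r_j)$. Choose a maximal $r_j$-separated set of heavy points of $U_j$, and extend it to a maximal $r_j$-separated subset $N_j$ of $U_j$. Then
\begin{equation}\label{heavy}
x\in U_j\text{ heavy at level }j\quad\Longrightarrow\quad d(x,N_j)<r_j/20 .
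\end{equation}

Elements of $N_j$ are called vertices of level $j$. A vertex $\alpha$ has a position $x_\alpha$, a scale $r_\alpha=r_j$, and a chart $\varphi_\alpha=\varphi_{x_\alpha,j}$. Two vertices of level $j$ are \emph{neighbours} if their distance is at most $10r_j$. By (A1), the number of neighbours of a vertex is bounded in terms of $n$. The \emph{parent} of a vertex of level $j+1$ is a nearest vertex of level $j$.

Let $g_{\alpha\beta}$ be the map given by (A2), so that $\varphi_\alpha$ is close to $g_{\alpha\beta}\varphi_\beta$. We take $g_{\alpha\alpha}=\id$. Set
$$
\eps_j(x)=\omega\bigl(\mu(B(x,D'r_j))\bigr),\qquad D'=D+30 .
$$
Let $\alpha,\beta,\gamma$ have nondecreasing levels in $\{j,j+1\}$ and lie within $15r_j$ of $x$. Suppose that $d(x_\beta,x_\gamma)\le20r_\beta$, and that (A2) applies to the three pairs. Then
\begin{equation}\label{cocycle}
g_{\alpha\beta}g_{\beta\gamma}=(\id+O(\eps_j(x)))\,g_{\alpha\gamma}.
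\end{equation}
Indeed, the affine maps $g_{\alpha\beta}g_{\beta\gamma}$ and $g_{\alpha\gamma}$ agree up to $O(\eps_j(x))$ on $\varphi_\gamma(B(x_\gamma,r_\gamma))$. This set is $\kappa$-dense in $B_{1/2}$, which suffices when $\kappa$ is small.

\subsection{The refinement scheme}

We attach an element $a_\alpha\in\A$ to each vertex. The map $\Phi$ will be close to $a_\alpha\varphi_\alpha$ near $x_\alpha$. For neighbours $\alpha,\beta$, the element $a_\alpha^{-1}a_\beta g_{\alpha\beta}^{-1}$ will be close to the identity. We write
$$
a_\alpha^{-1}a_\beta\, g_{\alpha\beta}^{-1}=\exp h_{\alpha\beta},\qquad h_{\alpha\beta}\in\mathcal P .
$$
Let $e_j(x)$ be the maximum of $|h_{\alpha\beta}|$ over $\alpha\in N_j\cap B(x,4r_j)$ and neighbours $\beta$ of $\alpha$.

At level $0$, let $a_\alpha$ be the map given by (A2) for the charts $\varphi_{x_0,0}$ and $\varphi_\alpha$. The argument for \eqref{cocycle} gives $e_0=O(\eps)$.

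Suppose that level $j$ has been treated. Fix smooth functions $\psi,\zeta:\he\to[0,1]$. The function $\psi$ equals $1$ on $B_2$ and is supported in $B_3$. The function $\zeta$ equals $1$ on $B_{1/5}$ and is supported in $B_{1/3}$. For a parent $\alpha$ of level $j$, and with $\beta,\gamma$ running over its neighbours, define on $B_2$
$$
\chi_{\alpha\beta}=(\psi\circ g_{\alpha\beta}^{-1})\prod_{\gamma\ne\beta}(1-\zeta\circ g_{\alpha\gamma}^{-1}),\qquad
\rho_{\alpha\beta}=\frac{\chi_{\alpha\beta}}{\sum_\gamma\chi_{\alpha\gamma}},
$$
and
$$
H_\alpha=\sum_\beta\rho_{\alpha\beta}h_{\alpha\beta}.
$$

By (A1), the points $g_{\alpha\beta}(0)$ are $0.9$-separated, and they are $1.1$-dense in $B_2$. (Here we use $B(x_\alpha,3r_j)\subset U_j$.) So the supports of the functions $\zeta\circ g_{\alpha\gamma}^{-1}$ are disjoint, and $\sum_\gamma\chi_{\alpha\gamma}\ge1$ on $B_2$. The $\rho_{\alpha\beta}$ are therefore bounded in $C^3$ in terms of $n$ only. Since $\rho_{\alpha\alpha}=1$ on $B_{1/5}$ and $h_{\alpha\alpha}=0$, we have $H_\alpha=0$ on $B_{1/5}$.

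If $\alpha'$ has parent $\alpha$, define
\begin{equation}\label{scheme}
a_{\alpha'}=a_\alpha\exp(J_pH_\alpha)\,g_{\alpha\alpha'},\qquad p=g_{\alpha\alpha'}(0).
\end{equation}
In particular,
\begin{equation}\label{plateau}
d(x_\alpha,x_{\alpha'})\le r_j/10\quad\Longrightarrow\quad a_{\alpha'}=a_\alpha g_{\alpha\alpha'} .
\end{equation}

\begin{lemma}\label{contract}
If $\lambda=\lambda(n)$ is small enough, and then $\eps_0$ is small enough, we have $e_j=O(\eps)$ for all $j$, and
$$
e_{j+1}(x)\le\tfrac12e_j(x)+O(\eps_j(x)).
$$
\end{lemma}

\begin{proof}
Let $\alpha',\beta'$ be neighbours of level $j+1$, with $x_{\alpha'}\in B(x,4r_{j+1})$. Their parents $\alpha,\beta$ are neighbours and lie in $B(x,4r_j)$. Write $e=e_j(x)$ and $\Delta=e^2+\eps_j(x)$. Put
$$
p=g_{\alpha\alpha'}(0),\qquad q'=g_{\beta\beta'}(0),\qquad q=g_{\alpha\beta}(q').
$$
By (A1) and (A2), $d_H(p,q)\le20\lambda$.

If $\gamma$ is a neighbour of both $\alpha$ and $\beta$, then
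$$
\exp h_{\alpha\gamma}=\exp(h_{\alpha\beta})\,\exp((g_{\alpha\beta})_*h_{\beta\gamma})\;g_{\alpha\beta}g_{\beta\gamma}g_{\alpha\gamma}^{-1}.
$$
By \eqref{cocycle}, this gives
$$
h_{\alpha\gamma}=h_{\alpha\beta}+(g_{\alpha\beta})_*h_{\beta\gamma}+O(\Delta).
$$
Every vertex that contributes to $H_\alpha$ near $q$, or to $H_\beta$ near $q'$, is such a common neighbour. Again by \eqref{cocycle}, $\rho_{\alpha\gamma}=\rho_{\beta\gamma}\circ g_{\alpha\beta}^{-1}+O(\eps_j(x))$ in $C^3$ near $q$. Summing over $\gamma$, we obtain
\begin{equation}\label{glue}
J_qH_\alpha=h_{\alpha\beta}+(g_{\alpha\beta})_*J_{q'}H_\beta+O(\Delta).
\end{equation}

On the other hand, \eqref{scheme} gives
\begin{multline*}
g_{\alpha\alpha'}\bigl(a_{\alpha'}^{-1}a_{\beta'}g_{\alpha'\beta'}^{-1}\bigr)g_{\alpha\alpha'}^{-1}
=\exp(-J_pH_\alpha)\exp(h_{\alpha\beta})\exp\bigl((g_{\alpha\beta})_*J_{q'}H_\beta\bigr)\\
\cdot\bigl(g_{\alpha\beta}g_{\beta\beta'}g_{\alpha'\beta'}^{-1}g_{\alpha\alpha'}^{-1}\bigr).
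\end{multline*}
The last factor is $\id+O(\eps_j(x))$, because both $g_{\alpha\beta}g_{\beta\beta'}$ and $g_{\alpha\alpha'}g_{\alpha'\beta'}$ are close to $g_{\alpha\beta'}$. By \eqref{glue}, the right hand side equals $\exp(J_qH_\alpha-J_pH_\alpha+O(\Delta))$. Now \eqref{taylor} gives
$$
|h_{\alpha'\beta'}|\le C_1\lambda e+O(e^2+\eps_j(x)),
$$
where $C_1$ depends only on $n$. Choose $\lambda$ with $C_1\lambda\le1/4$. Since $\eps_j\le\eps$, both claims follow by induction when $\eps_0$ is small.
\end{proof}

\subsection{The drift of the linear parts}

Fix $x\in B(x_0,1)$. Let $\alpha_j=\alpha_j(x)$ be a nearest vertex of level $j$, and put $L_j=L(a_{\alpha_j})/r_j$.

\begin{lemma}\label{drift}
We have $\dist(L_j,K)=O(\eps)$, uniformly in $j$ and $x$.
\end{lemma}

\begin{proof}
The parent $\beta$ of $\alpha_{j+1}$ is a neighbour of $\alpha_j$ and lies in $B(x,4r_j)$. Hence
\begin{equation}\label{step}
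a_{\alpha_j}^{-1}a_{\alpha_{j+1}}=(\id+O(e_j(x)))\,g_{\alpha_j\beta}\,g_{\beta\alpha_{j+1}},
\end{equation}
and $L_{j+1}\in L_j(\id+O(e_j(x)))K$.

If $x$ is heavy at level $j$, then \eqref{heavy} shows that $\alpha_{j+1}$ is within $r_j/10$ of $\alpha_j$. So $\beta=\alpha_j$, and \eqref{plateau} gives $L_{j+1}\in L_jK$. Since $L_0\in K$ and $K$ is orthogonal, it suffices to prove
$$
\sum_{j\in I}e_j(x)=O(\eps),
$$
where $I$ is the set of levels at which $x$ is not heavy.

Put $m(r)=\mu(B(x,r))$. By Lemma \ref{contract},
$$
e_j(x)\le C2^{-j}\eps+C\sum_{l=1}^{j}2^{-l}\,\omega(m(D'r_{j-l})).
$$
Fix $l\ge1$ and $k\ge0$. Suppose that $j<j'$ belong to $I$, and that both $m(D'r_{j-l})$ and $m(D'r_{j'-l})$ lie in $(2^{-k-1},2^{-k}]$. If $D'r_{j'-l}\le r_j/40$, then
$$
m(D'r_{j'-l})\le m(r_j/40)\le\tfrac12m(2r_j)\le\tfrac12m(D'r_{j-l})\le2^{-k-1},
$$
which is a contradiction. Thus $j'-j\le l+C$, and there are at most $l+C$ such levels. As $\omega(0)=0$, we conclude that
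$$
\sum_{j\in I}e_j(x)\le C\eps+C\sum_{l\ge1}2^{-l}(l+C)\sum_{k\ge0}\omega(2^{-k})=O(\eps).\qedhere
$$
\end{proof}

\subsection{Proof of Proposition \ref{param}}

Put $\Phi_j(x)=a_{\alpha_j}\varphi_{\alpha_j}(x)$. By \eqref{step} and (A2),
$$
|a_{\alpha_j}^{-1}\Phi_{j+1}(x)-a_{\alpha_j}^{-1}\Phi_j(x)|=O(\eps).
$$
By Lemma \ref{drift}, $d_H(a_{\alpha_i}(0),a_{\alpha_{i+1}}(0))=O(r_i)$. So, for $i\ge j$, the map $a_{\alpha_j}^{-1}a_{\alpha_i}$ sends $0$ into a fixed bounded set and has linear part $O(\lambda^{i-j})$. Its Euclidean Lipschitz constant is then $O(\lambda^{i-j})$. Summing a geometric series, we find that $\Phi_j(x)$ has a limit $\Phi(x)$, and that
$$
|a_{\alpha_j}^{-1}\Phi(x)-\varphi_{\alpha_j}(x)|=O(\eps).
$$
If $y\in B(x,2r_j)\cap B(x_0,1)$, then $\alpha_j(y)$ is a neighbour of $\alpha_j(x)$. So the same estimate holds at $y$, with the vertex $\alpha_j(x)$. By (A2) we may pass from $\varphi_{\alpha_j}$ to $\varphi_{x,j}$, and by Lemma \ref{drift} we may move the linear part into $r_jK$. This proves \eqref{close}. A left translation gives $\Phi(x_0)=0$.

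Given $x\ne y$, choose $j$ with $2r_{j+1}\le d(x,y)<2r_j$. By \eqref{close} and (A1),
$$
|d_H(\Phi(x),\Phi(y))-d(x,y)|\le2\kappa r_j .
$$
So $\Phi$ is $2$-bi-Lipschitz.

Finally, let $q\in B_{1/3}$ and $y_0=x_0$. Suppose that $d_H(\Phi(y_j),q)\le r_j/3$. Then (A1) and \eqref{close} provide $y_{j+1}$ with
$$
d(y_j,y_{j+1})\le r_j/2,\qquad d_H(\Phi(y_{j+1}),q)\le2\kappa r_j\le r_{j+1}/3 .
$$
The sequence $(y_j)$ stays in $B(x_0,2/3)$ and converges to a preimage of $q$. \qed

\section{Flat metric spaces: proof of Theorem \ref{T3}}\label{S4}

We need a linear stability estimate for rough isometries of the Kor\'anyi distance.

\begin{lemma}\label{stab}
Let $S$ be a set and $\varphi,\varphi':S\to B_{40}$. Suppose that $\varphi(S)$ is $\eps$-dense in $B_1$, and that for all $y,y'\in S$,
$$
|d_H(\varphi(y),\varphi(y'))-d_H(\varphi'(y),\varphi'(y'))|\le\eps .
$$
Then $|\varphi'-g\varphi|\le C(n)\eps$ for some motion $g$.
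\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. The kernel $d_H(p,p')^4$ is a symmetric polynomial. Let $w=(w_1,\dots,w_N)$ be a basis of the span $\mathcal W$ of the functions $d_H(\cdot,p')^4$. Then
$$
d_H(p,p')^4=b(w(p),w(p'))
$$
for a nondegenerate symmetric form $b$. The space $\mathcal W$ is invariant under left translations. Differentiating $|z|^4+16t^2$ along right invariant fields shows that it contains $t$, $1$ and the components of $z$.

Choose $y_1,\dots,y_N\in S$ such that the vectors $w(\varphi(y_i))$ are close to a fixed basis of $\R^N$. Define a linear map $\Lambda$ by $\Lambda w(\varphi(y_i))=w(\varphi'(y_i))$. It is bounded and preserves $b$ up to $O(\eps)$. Pairing with the vectors $w(\varphi'(y_i))$ gives $w\circ\varphi'=\Lambda\, w\circ\varphi+O(\eps)$. Hence $\varphi'=P\circ\varphi+O(\eps)$, for a polynomial map $P$ in a bounded subset of $\mathcal W^{2n+1}$.

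The polynomial
$$
\mathcal E(P)(p,p')=d_H(P(p),P(p'))^4-d_H(p,p')^4
$$
has bounded degree and is $O(\eps)$ on $\varphi(S)\times\varphi(S)$. So its coefficients are $O(\eps)$.

The zeros of $\mathcal E$ are the motions, and $\mathcal E(gP)=\mathcal E(P)$ for every motion $g$. A vector field in the kernel of the differential of $\mathcal E$ at the identity has a local flow by isometries. So this kernel is the tangent space to the group of motions. It follows that the distance from $P$ to this group is at most $C|\mathcal E(P)|$ near the identity. By invariance and compactness, the same holds on bounded sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Rescale so that flatness is assumed for radii at most $100$. Let $\varphi_{x,j}$ be the map given by the flatness of $B(x,100r_j)$, followed by $\delta_{1/r_j}$. Then (A1) holds with $100\eps$ in place of $\kappa$.

For (A2), apply Lemma \ref{stab} on $B(y,30r_i)$ to the maps
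$$
\varphi_{y,i}\quad\text{and}\quad\delta_{r_j/r_i}\bigl(\varphi_{x,j}(y)^{-1}\cdot\varphi_{x,j}\bigr).
$$
The error is at most $C\omega(\mu(B(x,130r_j)))$. We thus have a $(C\eps,130)$-atlas with $K=K_0$, and Proposition \ref{param} gives $\Phi$.

The Kor\'anyi distance is a Euclidean Lipschitz function on the set of pairs in $B_3$ at distance at least $\lambda$. So if $2r_{j+1}\le d(x,y)<2r_j$, then \eqref{close} gives
$$
d_H(\Phi(x),\Phi(y))=d(x,y)+O(\eps r_j).
$$
Hence $\Phi$ is $(1+C\eps)$-bi-Lipschitz. This proves the local statement.

In the global case we obtain such maps on $B(x_0,r)$ for every $r$, with images containing $B_{r/3}$. In particular $X$ is proper. By the Arzel\`a--Ascoli theorem, a subsequence converges to a bi-Lipschitz map of $X$ onto $\he$.
\end{proof}

\begin{remark}\label{lp}
For $k\in\mathbb Z$, let $Z_k$ be a maximal $2^{-k}$-separated subset of $X$. Suppose that $B(x,2^{3-k})$ is $\beta_{k,x}$-flat for $x\in Z_k$, and that $\sum_{k,x}\beta_{k,x}^p\le\eps^p$ for some $1\le p<\infty$. Let $\mu$ be the sum of the point masses $(\beta_{k,x}/\eps)^p$ at the points $x\in Z_k$. Then every ball $B$ is $C\eps\mu(B)^{1/p}$-flat. So if $p\eps$ is small, $X$ is $(1+Cp\eps)$-bi-Lipschitz to $\he$.
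\end{remark}

\section{Contact manifolds with small curvature}\label{S5}

\subsection{The general statement}

Let $\eta^0$ be a contact form on $M$. Let $\xi=\ker\eta^0$ carry a Hermitian structure whose K\"ahler form is $-d\eta^0|_\xi$. Fix a reduction of the unitary frame bundle of $\xi$ to a closed subgroup $K\subset U(n)$, a $K$-connection, and a projection $TM\to\xi$.

In a local $K$-frame, the projection is an $\R^{2n}$-valued $1$-form $\eta$, and the connection is a matrix valued $1$-form $A$. The triple $(\eta^0,\eta,A)$ is a Cartan connection modelled on the group of $K$-motions. Its curvature $\Omega$ has the components
$$
\Omega^0=d\eta^0+\sum_i\eta^i\wedge\eta^{n+i},\qquad\Theta=d\eta+A\wedge\eta,\qquad F=dA+A\wedge A,
$$
and $\Omega^0|_\xi=0$. For $n\ge2$, put
$$
\|\Omega\|_U=\|\Theta|_\xi\|_{L^Q(U)}+\|F|_\xi\|_{L^{Q/2}(U)} .
$$

For $n=1$, we proceed as in the definition of Rumin's second order differential. There is a unique way to add multiples of $\eta^0$ to $\eta$ and $A$ so that $\Omega|_\xi=0$, and we do so. Each component of $\Omega$ then has the form $\eta^0\wedge\beta$, and its size is by definition that of $\beta|_\xi$. Put
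$$
\|\Omega\|_U=\|\Omega^0\|_{L^4(U)}+\|\Theta\|_{L^2(U)}+\|F\|_{L^{4/3}(U)} .
$$
In both cases, $\|\Omega\|$ is invariant under rescaling of the metric.

\begin{theorem}\label{general}
There is $C=C(n)$, and for every $v>0$ there are $\eps_0,c>0$, with the following property. Let $B(x,r)$ be $v$-noncollapsed, with $\|\Omega\|_{B(x,r)}\le\eps$, where $0<\eps\le\eps_0$. Then there is a smooth contact embedding $\Phi:B(x,cr)\to\he$ with $\Phi(x)=0$, whose image contains $B_{cr/2}$, and whose horizontal differential, read in $K$-frames, is within $C\eps$ of $K$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
For Theorem \ref{T1}, take $K=U(n)$ and the Tanaka--Webster connection. By the structure equations \cite{We}, $\Omega^0=0$, $\Theta|_\xi=0$, and $|F|_\xi|\le C(|R|+|\tau|)$.

When $n=1$, the vertical parts of $\Theta$ and $F$ are linear in $\tau$ and $\nabla_b\tau$ respectively. The normalization adds to $A$ a constant multiple of $R\eta^0$. After it, $|\Theta|\le C(|R|+|\tau|)$ and $|F|\le C(|\nabla_bR|+|\nabla_b\tau|)$. So $\|\Omega\|\le CE$ in all dimensions.

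For Theorem \ref{T2}, take $K$ trivial and $A=0$. If $n\ge2$, add multiples of $\eta^0$ to $\eta$ so that $d\eta|_\xi$ is primitive; it then represents $d_c\eta$. If $n=1$, the normalization gives $\Theta=d_c\eta$, and $|\Omega^0|$ equals the original $|d\eta|_\xi|$. Again $\|\Omega\|\le CE$.

This proves the local statements. The map $\Phi$ is $(1+C\eps)$-bi-Lipschitz on $B(x,cr/10)$. Letting $r\to\infty$, the Arzel\`a--Ascoli theorem gives the global homeomorphism, and the bound on $\eta-dz$ passes to the weak$^*$ limit. Every compact subset of $M$ has a neighbourhood with a contact embedding in $\he$, so $M$ is tight.
\end{proof}

We record how curvature provides a measure. Suppose that $\|\Omega\|_U\le\eps$. Let $\mu_\Omega$ be one third of the sum of the measures $\eps^{-p}|\Omega_*|^p\vol$ on $U$, where $\|\Omega_*\|_{L^p}$ runs over the terms of $\|\Omega\|$. Its mass is at most $1$, and
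\begin{equation}\label{mu}
\|\Omega\|_B\le C\eps\,\mu_\Omega(B)^{1/Q}\qquad\text{for }B\subset U .
\end{equation}

\subsection{Smoothing}

By Darboux's theorem, each point $x$ has a chart $\chi_x$ with $\chi_x(x)=0$ and $\chi_x^*\theta=\eta^0$, whose differential on $\xi_x$ is a $K$-frame. For $x$ in a compact set, these charts can be taken of uniform size and bounded in every $C^k$. These bounds depend on $M$ and are used only qualitatively.

\begin{lemma}\label{smooth}
In Proposition \ref{param}, let $X=M$, with $B(x_0,30)$ relatively compact, and let $\eps>0$. The group of the atlas is either $K$ or $K_0$; in the second case frames are unitary frames. Suppose that, for all large $j$ and all $x\in B(x_0,1)$, the chart $\varphi_{x,j}$ is within $O(\eps)$ of $g\,\delta_{1/r_j}\chi_x$ on $B(x,2r_j)$, for a motion $g$ with linear part in that group.

Then $\Phi$ is a uniform limit on $B(x_0,1/2)$ of smooth contact embeddings which send $x_0$ to $0$, whose images contain $B_{1/3}$, and whose horizontal differentials are within $O(\eps)$ of that group.
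\end{lemma}

\begin{proof}
Let $r=r_j$ be very small, and let $\{x_\alpha\}$ be an $r/10$-net of $B(x_0,3/4)$. By \eqref{close} there are motions $g_\alpha$ such that $\Psi_\alpha=g_\alpha\chi_{x_\alpha}$ approximates $\Phi$ in the following sense. Use $\delta_{1/r}\chi_{x_\alpha}$ as a coordinate in the source, and $(g_\alpha\delta_r)^{-1}$ in the target. Then $\Psi_\alpha$ is the identity, and $\Phi=\id+O(\eps)$ on $B(x_\alpha,2r)$.

In these coordinates, a nearby $\Psi_\beta$ is a rescaled smooth contact map. It therefore differs from an affine map by $o(1)$ in $C^3$ as $r\to0$. It is $\id+O(\eps)$ on the overlap, hence $\id+O(\eps)$ in $C^3$. In particular all the $c(g_\alpha)$ have the same sign, which we may take to be positive.

Let $(\rho_\alpha)$ be a partition of unity subordinate to the balls $B(x_\alpha,r/2)$, with bounded derivatives in these coordinates. Put $\Psi=\sum\rho_\alpha\Psi_\alpha$. Convex combinations commute with $\A$, so $\Psi=\id+O(\eps)$ in $C^3$ in each coordinate system.

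The forms $\theta_s=(1-s)\eta^0+s\Psi^*\theta$, divided by $r^2$, are then $\theta+O(\eps)$ in $C^2$. So they are contact forms. Following the proof of Gray's theorem \cite[Section 2.2]{Ge}, define $V_s\in\ker\theta_s$ by requiring $\iota_{V_s}d\theta_s=-\dot\theta_s$ on $\ker\theta_s$. This field is $O(\eps)$ in $C^1$ in each coordinate system. If $f$ is its time one flow, then $\Psi\circ f$ is a contact map, and it is $\id+O(\eps)$ in $C^1$. This gives the bound on its horizontal differential.

The map $\Psi\circ f$ is injective on balls of radius $r/4$. It is within $O(\sqrt\eps\,r)$ of the $2$-bi-Lipschitz map $\Phi$, so it is injective. After a small left translation it sends $x_0$ to $0$. Lifting geodesics issued from $0$ shows that its image contains $B_{1/3}$.
\end{proof}

\subsection{Holonomy of random loops}

A small constant $\kappa_1=\kappa_1(n)$ is fixed below. A \emph{good chart of radius $r$} at $x$ is a smooth contact embedding $B_r\to M$ which sends $0$ to $x$ and changes horizontal lengths by a factor at most $1+\kappa_1$. We identify $B_r$ with its image. On $B_{r/4}$, the distances $d$ and $d_H$ agree up to the factor $1+\kappa_1$.

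A horizontal path, with a $K$-frame at each end, has a \emph{development}. This is the $K$-motion obtained by integrating the Cartan connection along the path. Developments multiply under concatenation. The development of a loop $\gamma$ is its holonomy $\hol(\gamma)$.

\begin{lemma}\label{holonomy}
There are $R_1,C$, depending on $n$, such that in a good chart of radius $R_1$, every horizontal loop $\gamma$ at $0$ of length at most $10^4$ satisfies
$$
\int_{B_2}|\hol(p\cdot\gamma)-\id|\,dp\le C\|\Omega\|_{B_{R_1}} .
$$
\end{lemma}

\begin{proof}
Parametrize $\gamma$ on $[0,1]$ with constant speed. We contract it by a homotopy $\gamma_s(u)$ of horizontal loops at $0$, whose Euclidean Lipschitz constant is bounded in terms of $n$. For $n=1$, take $\gamma_s=\delta_s\gamma$. For $n\ge2$, the homotopy can be taken Lipschitz for $d_H$. Indeed, every $L$-Lipschitz map $S^1\to\he$ extends to a $C(n)L$-Lipschitz map of the disc \cite[Theorem 1.1]{WY}.

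Developments along arcs of $p\cdot\gamma_s$ are bounded, because these arcs are horizontal and have bounded length. The formula for the variation of holonomy therefore gives
$$
|\hol(p\cdot\gamma)-\id|\le C\int_0^1\!\!\int_0^1|\Omega(\partial_s(p\cdot\gamma_s),\partial_u(p\cdot\gamma_s))|\,du\,ds .
$$
(For Lipschitz homotopies, this follows by smooth approximation.)

If $n\ge2$, both vectors are horizontal and bounded almost everywhere. If $n=1$, the second vector is horizontal and bounded, and $\Omega=\eta^0\wedge\beta$. Moreover $\eta^0$ is bounded on the first vector, since $\eta^0$ is a bounded multiple of $\theta$ in a good chart. In both cases, the integrand is bounded by the sizes that enter $\|\Omega\|$, taken at the point $p\cdot\gamma_s(u)$. Integrate in $p$, and use the right invariance of Haar measure and H\"older's inequality.
\end{proof}

\subsection{Improving a chart}

\begin{proposition}\label{improve}
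There are $\kappa_1,\eps_1,c_1,C>0$, depending only on $n$, with the following property. If $x_0$ has a good chart of radius $r$, and $\|\Omega\|_{B(x_0,2r)}\le\eps$ with $0<\eps\le\eps_1$, then the conclusion of Theorem \ref{general} holds on $B(x_0,c_1r)$.
\end{proposition}

\begin{proof}
Rescale so that $r$ is a large constant depending on $n$. We construct an atlas around $x_0$.

\smallskip
\noindent{\bf Step 1: a network of paths.}
For $j\ge0$, let $Z_j$ be a maximal $r_j$-separated subset of $B_{1000}$ for $d_H$. Call $z\in Z_j$ and $z'\in Z_j\cup Z_{j+1}$ adjacent if $d_H(z,z')\le1000r_j$. Choose independent uniformly distributed points $b_z$ in the $d_H$-balls of centre $z$ and radius $r_j$, for $z\in Z_j$.

Join the points $b_z,b_{z'}$ of each adjacent pair by a $d_H$-geodesic, chosen in a Borel and left equivariant way. Three mutually adjacent elements $z,z',z''$, with $z$ of lowest level $j$, determine a triangular loop. Let $Y$ be the distance from the identity to its holonomy conjugated by $\delta_{1/r_j}$.

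For fixed $b_z^{-1}b_{z'}$ and $b_z^{-1}b_{z''}$, this loop is the left translate by $b_z$ of a fixed loop. So Lemma \ref{holonomy}, rescaled, gives
$$
\mathbb E\,Y\le C\|\Omega\|_{B(z,Cr_j)} .
$$
Each $z$ belongs to at most $N=N(n)$ triangles. Fix the points $b_z$ one after another. By Markov's inequality, each can be chosen so that the conditional expectation of every $Y$ involving it is multiplied by at most $2N$. Each $Y$ involves three points. We obtain a network in which every triangle satisfies
\begin{equation}\label{triangle}
Y\le C\|\Omega\|_{B(z,Cr_j)} .
\end{equation}

\smallskip
\noindent{\bf Step 2: the charts, and (A2).}
Fix a $K$-frame at each $b_z$. For $y\in B_{1000}$, let $z_i(y)$ be a nearest element of $Z_i$. For $z\in Z_j$ with $d_H(z,y)\le400r_j$, follow the edges of the network through
$$
b_z,\ b_{z_{j+1}(y)},\ b_{z_{j+2}(y)},\ \dots
$$
This is a horizontal path of length $O(r_j)$ which ends at $y$. Let $\varphi_z(y)$ be the image of $0$ under its development, followed by $\delta_{1/r_j}$.

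Let $z'\in Z_i$ be adjacent to $z$, with $i\in\{j,j+1\}$. Let $g$ be the development of the edge from $b_z$ to $b_{z'}$, and put $g_{zz'}=\delta_{1/r_j}\,g\,\delta_{r_i}$. The paths that define $\varphi_z(y)$ and $g_{zz'}\varphi_{z'}(y)$ differ by the triangle $(z,z',z_{j+1}(y))$. When $i=j+1$, they also differ by the triangle $(z',z_{j+1}(y),z_{j+2}(y))$. By \eqref{triangle},
$$
|\varphi_z(y)-g_{zz'}\varphi_{z'}(y)|\le C\|\Omega\|_{B(z,Cr_j)} .
$$

For $x\in B(x_0,500)$ and $z=z_j(x)$, set $\varphi_{x,j}=\varphi_z(x)^{-1}\cdot\varphi_z$ on $B(x,300r_j)$. By \eqref{mu}, (A2) holds with
$$
\mu=\mu_\Omega,\qquad\omega(s)=C\eps s^{1/Q},\qquad D=D(n).
$$
It even holds for $d(x,y)\le200r_j$.

Up to a rotation in $K$ and the dilation $\delta_{1/r_j}$, the point $\varphi_{x,j}(y)$ is the endpoint of the development of a horizontal path of length $O(r_j)$ from $x$ to $y$. In the chart $\chi_x$ and a suitable frame, along such a path, $\eta|_\xi$ tends to $dz$ and parallel transport tends to the identity as $j\to\infty$. So $\varphi_{x,j}$ differs from $\delta_{1/r_j}\chi_x$ by a rotation in $K$ and an error $o(1)$, uniformly in $x$. Therefore the hypothesis of Lemma \ref{smooth} holds, and so does (A1) for all large $j$.

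\smallskip
\noindent{\bf Step 3: (A1) at all levels.}
Let $s_j=30+210\sum_{i<j}r_i$, so that $s_j<250$. We prove (A1) for $x\in B(x_0,s_j)$ by downward induction on $j$. Assume it at all levels greater than $j$, and write $\varphi=\varphi_{x,j}$.

Let $y\in B(x,200r_j)$. With $r_{j+1}$ as unit of length, the charts of levels greater than $j$ form an atlas around $y$. Proposition \ref{param} and Lemma \ref{smooth} give a contact embedding of $B(y,r_{j+1}/2)$. It changes horizontal lengths by a factor $1+O(\eps)$, and its image contains a ball of radius $r_{j+1}/3$ about the image of $y$. By \eqref{close} and (A2), it agrees with $\varphi$ up to a motion, the dilation $\delta_{1/r_j}$, and an error $O(\eps)$.

Cut a geodesic of $M$ into boundedly many arcs of length at most $r_{j+1}/10$. We obtain, for $y,y'\in B(x,100r_j)$,
$$
d_H(\varphi(y),\varphi(y'))\le d(y,y')/r_j+O(\sqrt\eps).
$$
In the same way, cut a geodesic of $\he$ issued from $0$ into short arcs and lift them successively. This shows that $\varphi(B(x,100r_j))$ is $O(\sqrt\eps)$-dense in $B_{100}$.

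Through the good chart, the ball $B(x,100r_j)$, rescaled by $1/r_j$, is $O(\kappa_1)$-close to $B_{100}$ in the Gromov--Hausdorff distance. Along any sequence of such data with $\kappa_1,\eps\to0$, the maps $\varphi$ subconverge to a $1$-Lipschitz map of $\overline{B_{100}}$ onto itself. A $1$-Lipschitz map of a compact metric space onto itself is an isometry \cite[Theorem 1.6.15]{BBI}. So (A1) holds at level $j$, provided $\kappa_1$ and $\eps_1$ are small in terms of $n$.

\smallskip
We now have a $(C\eps,D)$-atlas around $x_0$. Proposition \ref{param} and Lemma \ref{smooth} conclude the proof.
\end{proof}

\section{Charts of definite size: proof of Theorem \ref{general}}\label{S6}

\subsection{Almost isometric contact maps}

The next lemma belongs to the stability theory of \cite{AM,IV}. We include a proof, which uses the harmonic approximation of \cite{FJM}.

\begin{lemma}\label{john}
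Let $f:B_8\to\he$ be a smooth contact map with $f(0)=0$, whose horizontal differential is within $\eps$ of $K_0$. Then $|f-g|\le C\eps^{a}$ on $B_1$ for some motion $g$, where $a=1/(4Q)$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small and that $P=(W_kw_i)_{ik}$ is within $\eps$ of $U(n)$, where $f=(w,t')$. Write $f^*\theta=c\theta$, so that $c=1+O(\eps)$.

The forms $\iota_{W_i}\vol$ are closed, and so are their pullbacks. Thus
$$
\sum_kW_k\bigl(c^{n+1}(P^{-1})_{ki}\bigr)=0,\qquad\text{with}\quad c^{n+1}(P^{-1})_{ki}=W_kw_i+O(\eps).
$$
Let $\Delta=\sum W_k^2$, and let $\tilde w$ be the $\Delta$-harmonic map on $B_7$ with the boundary values of $w$. The energy estimate gives $\|\nabla_H(w-\tilde w)\|_{L^2}=O(\eps)$. By hypoellipticity, $\tilde w$ is bounded in $C^k(B_6)$ for every $k$.

The equation $|\nabla_H\tilde w|^2=2n$ and the tangential Cauchy--Riemann equations $\bar Z_k\tilde w=0$, with $\tilde w$ viewed in $\mathbb C^n$, hold up to $O(\eps)$ in $L^1$. By interpolation, they hold up to $O(\eps^{1/2})$ in $C^2(B_5)$.

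Now $\Delta-4\sum Z_k\bar Z_k$ is a nonzero multiple of $\partial_t$. So $\partial_t\tilde w=O(\eps^{1/2})$ in $C^1$. Each commutator $[\Delta,W_k]$ is a multiple of some $W_l\partial_t$. Hence the identity
$$
\tfrac12\Delta|\nabla_H\tilde w|^2=|\nabla_H^2\tilde w|^2+\sum_k\langle W_k\tilde w,[\Delta,W_k]\tilde w\rangle
$$
gives $|\nabla_H^2\tilde w|=O(\eps^{1/4})$ on $B_5$.

After a rotation, $\|P-\id\|_{L^2(B_5)}=O(\eps^{1/4})$. Since $P$ is bounded, $\|P-\id\|_{L^{2Q}(B_5)}=O(\eps^a)$. Morrey's inequality on Carnot--Carath\'eodory balls \cite{HK} gives $|w-z|=O(\eps^a)$. By the contact condition,
$$
2\nabla_H(t'-t)=\sigma(w,\nabla_Hw)-\sigma(z,\nabla_Hz),
$$
which is $O(\eps^a)$ in $L^{2Q}$. Morrey's inequality gives $|t'-t|=O(\eps^a)$.
\end{proof}

\subsection{Enlarging a chart}

\begin{lemma}\label{enlarge}
For every $v>0$ there are $\Lambda\ge1$ and $\eps_2>0$ with the following property. Suppose that $B(x,2\Lambda r)$ is $v$-noncollapsed, that $\|\Omega\|_{B(x,2\Lambda r)}\le\eps_2$, and that every point of $B(x,\Lambda r)$ has a good chart of radius $r$. Then $x$ has a good chart of radius $8r$.
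\end{lemma}

\begin{proof}
Suppose not. Take counterexamples $(M_k,x_k)$ with $\Lambda\to\infty$ and $\eps_2\to0$, normalized so that $r=1/100$. Below, $o(1)$ refers to $k\to\infty$.

By Proposition \ref{improve}, balls of a fixed small radius in $M_k$, at bounded distance from $x_k$, have $(1+o(1))$-bi-Lipschitz charts in $\he$. So a subsequence converges in the pointed Gromov--Hausdorff sense to a complete length space $X$ which is locally isometric to $\he$. Local isometries of $\he$ extend to motions. Hence $X=\Gamma\backslash\he$, where $\Gamma$ is a discrete group of motions acting freely.

Counting separated points, we see that the noncollapsing assumption passes to the limit: balls of large radius $s$ in $X$ have volume at least $c(n)vs^Q$. Lift such a ball injectively into $B_s$. Any finite number of $\Gamma$-translates of the lift are disjoint, and they lie in a ball of radius $s+O(1)$. Letting $s\to\infty$ shows that $\Gamma$ is finite. A finite group of affine maps has a fixed point, so $\Gamma$ is trivial and $X=\he$.

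We construct an atlas around $x_k$, with group $K_0$. Let $\mu$ be the average of $\mu_\Omega$ and the normalized volume of a large fixed ball about $x_k$. Let $j_0=j_0(n)$ be large.

For $j\ge j_0$, apply Proposition \ref{improve} at $y$, to a good chart whose radius is a large multiple of $r_j$. Let $\varphi_{y,j}$ be the resulting map, followed by $\delta_{1/r_j}$. By \eqref{mu}, its distortion is $1+o(1)\mu(B(y,Cr_j))^{1/Q}$. So (A1) holds. Lemma \ref{john}, applied to the transition maps, gives (A2) with
$$
\omega(s)=o(1)\,s^{a/Q},\qquad D=D(n).
$$
The same lemma shows that the hypothesis of Lemma \ref{smooth} holds.

For $j<j_0$, take for $\varphi_{y,j}$ the rescaled Gromov--Hausdorff approximations. Then (A1) holds for large $k$. The errors in (A2) are $o(1)$, because limits of transition maps are isometries between balls of $\he$, hence motions. At these finitely many levels, $\mu(B(y,Dr_j))$ is bounded below. So (A2) again holds with a function $\omega$ of the above form.

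By Proposition \ref{param} and Lemma \ref{smooth}, there is a contact embedding of $B(x_k,1/2)$ with distortion $1+o(1)$, whose image contains $B_{1/3}$. For large $k$, its inverse is a good chart of radius $1/3>8r$. This is a contradiction.
\end{proof}

\subsection{End of the proof}

Let $r=1$, let $\eps_0=\min(\eps_1,\eps_2)$, and put $\ell(y)=1-d(x,y)$. Call $s>0$ \emph{admissible} if every $y\in B(x,1)$ has a good chart of radius $s\ell(y)$. By Darboux's theorem and relative compactness, all small enough $s$ are admissible.

Let $s\le1/(4\Lambda)$ be admissible, let $y\in B(x,1)$, and put $\rho=s\ell(y)/2$. On $B(y,\Lambda\rho)$ we have $\ell\ge\ell(y)/2$, so all points of this ball have good charts of radius $\rho$. Also $B(y,2\Lambda\rho)\subset B(x,1)$. By Lemma \ref{enlarge}, $y$ has a good chart of radius $8\rho\ge2s\ell(y)$. Thus $2s$ is admissible.

It follows that $1/(4\Lambda)$ is admissible. In particular, $x$ has a good chart of radius $1/(4\Lambda)$. Proposition \ref{improve} gives Theorem \ref{general}, with $c=c_1/(4\Lambda)$. \qed

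\begin{remark}\label{sharp}
The flat quotients $\Gamma\backslash\he$ show that noncollapsing is needed in Theorem \ref{T1}. Next, take a pseudohermitian structure on $\R^3$ which is standard outside a compact set and contains an overtwisted disc. All its balls are $v$-noncollapsed for some $v$, and $E(\R^3)$ is finite. Shrinking the metric changes neither $v$ nor $E$, and it makes the disc arbitrarily small. So smallness of $E$ cannot be replaced by boundedness. The norms with lower exponents tend to zero under this shrinking, so the exponents cannot be lowered either.
\end{remark}

\end{document}
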